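# The Artin–Schreier theorem for the Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial finite subgroup of the profinite Grothendieck–Teichmüller group has order two and is generated by a conjugate of complex conjugation. As an application, we classify the finite groups of outer automorphisms of profinite pure mapping class groups of genus zero.

## 1. Introduction

Let $\widehat{GT}$ be Drinfeld's profinite Grothendieck–Teichmüller group [Dr]. Its elements are pairs $(\lambda,f)\in\widehat{\mathbb Z}^\times\times\widehat F_2$. The absolute Galois group $G_{\mathbb Q}$ embeds in $\widehat{GT}$, and complex conjugation maps to $c=(-1,1)$. The central question of the subject is whether the two groups are equal [Ih]. A standard test is to ask which group-theoretic properties of $G_{\mathbb Q}$ hold in $\widehat{GT}$; see [LS2] for questions of this kind.

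One of the most basic such properties is the Artin–Schreier theorem: every nontrivial finite subgroup of $G_{\mathbb Q}$ is conjugate to $\langle c\rangle$.

**Previous results.** Lochak and Schneps proved that the centralizer of $c$ in $\widehat{GT}$ is $\langle c\rangle$ [LS1, Proposition 4]. Boggi and Funar proved the analogous statement for inertia-preserving outer automorphisms of procongruence mapping class groups of any genus [BF]. Both results concern the given element $c$. The recent proof of the Deligne–Drinfeld conjecture [OAI] concerns the rational Lie algebra, which does not detect torsion in $\widehat{GT}$. To my knowledge, it was not known whether $\widehat{GT}$ has elements of odd prime order, whether it is virtually torsion-free, or whether its involutions are conjugate.

We settle all three questions.

**Theorem A.** *Every nontrivial finite subgroup of $\widehat{GT}$ is conjugate in $\widehat{GT}$ to $\langle c\rangle$.*

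In particular, every torsion element of $\widehat{GT}$ is conjugate to a Galois element, and the open subgroup $\{\lambda\equiv1 \bmod m\}$ is torsion-free for each $m\ge3$.

The proof also shows that the invertibility condition in the definition of $\widehat{GT}$ is redundant.

**Theorem B.** *Every pair $(\lambda,f)$ with $\lambda\in1+2\widehat{\mathbb Z}$ that satisfies the pentagon and the two hexagon equations is invertible. Thus Drinfeld's profinite monoid $\underline{\widehat{GT}}$ equals $\widehat{GT}$.*

Let $\Gamma_n$ be the pure mapping class group of the $n$-punctured sphere. Let $\Gamma_n^\pm$ be the full extended mapping class group, so that $\Gamma_n^\pm/\Gamma_n\cong\Sigma_n\times\mathbb Z/2$.

**Corollary C.** *For $n\ge5$, the map $\Gamma_n^\pm/\Gamma_n\to\operatorname{Out}(\widehat\Gamma_n)$ induces a bijection on conjugacy classes of finite subgroups. Every profinite group containing $\widehat\Gamma_n$ as an open normal subgroup is isomorphic to the profinite completion of a finite extension of $\Gamma_n$.*

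**Method.** The key idea comes from Boggi and Funar [BF]. In genus zero, an antiholomorphic involution that fixes the punctures fixes only finitely many profinite curves, and these determine the discrete structure inside the profinite one. We apply this idea to an *arbitrary* involution $\sigma\in\widehat{GT}$, and build a discrete structure from its fixed points.

We first show that $\sigma$ fixes exactly two cusps of a profinite punctured sphere (§3). This gives a $\sigma$-fixed associator satisfying the pentagon. A braiding then comes from the fixed points of a twist of $\sigma$, which models configurations containing a pair of complex conjugate points (§5). The hexagon follows from a dimension count (§6). The resulting element of $\widehat{GT}$ conjugates $c$ to $\sigma$.

Throughout, subgroups are closed and homomorphisms are continuous. We write $\lambda_p\in\mathbb Z_p$ for the $p$-component of $\lambda\in\widehat{\mathbb Z}$.

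## 2. Smith theory for free profinite groups

In this section, cohomology has coefficients in $\mathbb F_p$. We use the following theorem of Scheiderer ([Sch, Corollary 12.19], in the form of [BZ, Theorem 3.2]).

> Let $G$ be a profinite group with $\operatorname{vcd}_pG<\infty$ and no subgroup $(\mathbb Z/p)^2$. Suppose that its cohomology groups with coefficients in finite $\mathbb F_p[[G]]$-modules are finite. Then, for $i>\operatorname{vcd}_pG$, restriction is an isomorphism $H^i(G)\to\prod_T H^i(N_G(T))$, where $T$ runs over the subgroups of order $p$ up to conjugacy.

Let $F$ be a free profinite group of finite rank, and let $G=F\rtimes\langle\sigma\rangle$ with $\langle\sigma\rangle\cong\mathbb Z/p$. Each subgroup of order $p$ has a unique generator $t\in F\sigma$, and its normalizer is $\langle t\rangle\times C_F(t)$. Two such generators are $G$-conjugate if and only if they are $F$-conjugate.

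By the theorem there are finitely many classes. Choose representatives $t_1,\dots,t_r$ and put $C_j=C_F(t_j)$. Then
$$H^2(G)\xrightarrow{\ \sim\ }\bigoplus_{j=1}^r H^2(\langle t_j\rangle\times C_j).\tag{1}$$

**Lemma 1.**

(a) We have $1+\dim H^1(\langle\sigma\rangle,H^1(F))=r+\sum_j\dim H^1(C_j)$.

(b) Restriction gives a surjection $H^1(\langle\sigma\rangle,H^1(F))\to\bigoplus_jH^1(C_j)$.

(c) If $p$ is odd and $\sigma$ acts trivially on $H^1(F)$, then $r=1$.

(d) If $p=2$, then $t_1,\dots,t_r$ have linearly independent images in $H_1(G,\mathbb F_2)$.

(e) If $p=2$, then $r\ge1-\operatorname{tr}(\sigma\mid H_1(F,\mathbb Z_2))$.

*Proof.* Since $\operatorname{cd}_pF\le1$ and the extension splits, the Hochschild–Serre spectral sequence gives
$$0\to H^2(\langle\sigma\rangle)\to H^2(G)\to H^1(\langle\sigma\rangle,H^1(F))\to0.$$
Each $\langle t_j\rangle\times C_j$ has a sequence of the same form, with last term $H^1(C_j)$. These sequences are compatible with restriction, so (1) gives (a) and (b).

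Let $\varepsilon\in H^1(G)$ be the projection to $\mathbb Z/p$. In cases (c) and (d), the value at $\sigma$ of any 1-cocycle $\langle\sigma\rangle\to H^1(F)$ is $\sigma$-invariant, and so extends to a character of $G$. Hence $H^2(G)$ is spanned by $H^2(\langle\sigma\rangle)$ and $\varepsilon\cup H^1(G)$. By (1), $H^2(G)$ surjects onto $\bigoplus_jH^2(\langle t_j\rangle)$.

For odd $p$, the classes $\varepsilon\cup\chi$ vanish on each $\langle t_j\rangle$, which gives (c). For $p=2$ we have $H^2(G)=\varepsilon\cup H^1(G)$. Therefore $H^1(G)$ surjects onto $\bigoplus_jH^1(\langle t_j\rangle)$, which gives (d).

For (e), use the classification of $\mathbb Z_2[\mathbb Z/2]$-lattices to write
$$H_1(F,\mathbb Z_2)=L_+\oplus L_-\oplus L_0,$$
where $\sigma=\pm1$ on $L_\pm$ and $L_0$ is free over the group ring. Let $n_\pm$ be the rank of $L_\pm$. The source of the map in (b) has dimension $n_++n_-$. The image of $C_j$ in the lattice is $\sigma$-fixed, so it lies in $L_+\oplus L_0$. Thus the map in (b) kills the summand $\operatorname{Hom}(L_-,\mathbb F_2)$, and $\sum_j\dim H^1(C_j)\le n_+$. By (a), $r\ge1+n_-$. The trace of $\sigma$ is $n_+-n_-$, and (e) follows. ∎

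## 3. Punctured spheres

Let $n\ge3$, and let $\Pi$ be the profinite completion of $\langle x_1,\dots,x_n\mid x_1\cdots x_n=1\rangle$. A *cusp of type $i$* is a conjugate $I$ of the subgroup $\langle x_i\rangle$.

Each $\langle x_i\rangle$ is a free factor, hence malnormal [RZ, Theorem 9.1.12]. Using also the abelianization, we see that cusps are self-normalizing and that distinct cusps intersect trivially. A cusp $I$ of type $i$ contains a unique conjugate $x_I$ of $x_i$. The cusps form the profinite set $\mathcal C=\bigsqcup_i\Pi/\langle x_i\rangle$.

An endomorphism of $\Pi$ has *multiplier* $\lambda\in\widehat{\mathbb Z}$ if it sends each $x_i$ to a conjugate of $x_i^\lambda$.

An open subgroup $N$ corresponds to a finite cover $X_N$ of the punctured sphere, whose set of punctures is $N\backslash\mathcal C$. Write $[I]_N$ for the homology class in $N$ of $x_I^{[I:I\cap N]}$. The homology sequence of the compactification $\overline X_N$ is
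$$0\to\mathbb Z_p\xrightarrow{\ \mathrm{diag}\ }\mathbb Z_p[N\backslash\mathcal C]\to H_1(N,\mathbb Z_p)\to H_1(\overline X_N,\mathbb Z_p)\to0.\tag{2}$$
It remains exact modulo $p$.

**Lemma 2.** Let $N\le\Pi$ be open.

(a) Let $I_1,\dots,I_n$ be cusps of types $1,\dots,n$. Suppose that the classes $[I_i]_N$ are linearly dependent in $H_1(N,\mathbb F_p)$. Then $\Pi=NI_i$ for every $i$.

(b) Let $t$ be an involutive automorphism of $\Pi$ that preserves $N$ and has multiplier $\lambda$, with $\lambda_2=-1$. If $t$ fixes exactly $k$ elements of $N\backslash\mathcal C$, then its trace on $H_1(N,\mathbb Z_2)$ is $1-k$.

*Proof.* (a) By (2), a nontrivial relation involves every puncture. So $X_N$ has only one puncture of each type, which means that $N\backslash\Pi/I_i$ is a point.

(b) We have $t[I]_N=-[t(I)]_N$. By (2), the trace on the span of the punctures is $1-k$. It remains to show that the trace on the quotient is zero, and we may assume that $\overline X_N$ has positive genus.

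Let $\overline N=N/K$ be the profinite fundamental group of $\overline X_N$. The subgroup $K$ is generated by the groups $I\cap N$, so $H_1(K,\mathbb Z_2)_N$ is a quotient of $\mathbb Z_2[N\backslash\mathcal C]$. Since $N$ is free, the five-term sequence gives
$$H_2(\overline N,\mathbb Z_2)=\ker\bigl(H_1(K,\mathbb Z_2)_N\to H_1(N,\mathbb Z_2)\bigr).$$
By (2), this kernel is generated by the sum of all punctures, on which $t$ acts by $-1$.

A surface group and its profinite completion have the same cohomology with finite coefficients. Hence the cup product on $H^1(\overline N,\mathbb Q_2)$ is nondegenerate, and $t$ changes its sign. Both eigenspaces of $t$ are therefore isotropic, so they have equal dimension. ∎

**Theorem 3.** *Let $\sigma$ be an automorphism of $\Pi$ of prime order $p$, with multiplier $\lambda$. Then $p=2$ and $\lambda=-1$. The group $G=\Pi\rtimes\langle\sigma\rangle$ has exactly $n$ conjugacy classes of involutions, and $C_\Pi(t)=1$ for every involution $t\in G$.*

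*Proof.* We have $\lambda^p=1$. So either $\lambda_p=1$, or $p=2$ and $\lambda_2=-1$.

*Step 1: $\lambda_p=1$ is impossible.* Suppose that $\lambda_p=1$. Then $\sigma$ acts trivially on $L=H_1(\Pi,\mathbb Z_p)$, and $G$ maps onto $L\times\langle\sigma\rangle$. Since $L$ is torsion-free, every element of order $p$ in $\Pi\sigma$ maps to $(0,\sigma)$. By Lemma 1(c),(d), all these elements are conjugate to $\sigma$. Put $C=C_\Pi(\sigma)$. Lemma 1(a),(b) now give
$$H_1(C,\mathbb F_p)\xrightarrow{\ \sim\ }H_1(\Pi,\mathbb F_p).\tag{3}$$

Let $S$ be a Sylow pro-$p$ subgroup of $N_G(\langle x_i\rangle)$. It is an extension of $\mathbb Z/p$ by the $p$-part of $\langle x_i\rangle$, so it embeds in $L\times\langle\sigma\rangle$. If $(v,\sigma)\in S$, then $pv\in\mathbb Z_p[x_i]$. As $\mathbb Z_p[x_i]$ is a direct summand of $L$, it contains $v$. Thus $(0,\sigma)\in S$, and $S$ has an element of order $p$ in $\Pi\sigma$. This element is conjugate to $\sigma$, so $\sigma$ normalizes some cusp $I_i$ of type $i$.

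The $p$-component $y_i$ of $x_{I_i}$ lies in $C$. By (3), $\sum_i[y_i]=0$ in $H_1(C,\mathbb F_p)$. Let $N\supseteq C$ be open in $\Pi$. The index $[I_i:I_i\cap N]$ is prime to $p$, so $[y_i]$ is a unit multiple of $[I_i]_N$ in $H_1(N,\mathbb F_p)$. Lemma 2(a) gives $\Pi=NI_i$. By compactness, $\Pi=CI_i$.

It follows that $\gamma^{-1}\sigma(\gamma)\in I_i$ for all $\gamma\in\Pi$ and all $i$. Since $I_1\cap I_2=1$, we get $\sigma=1$, a contradiction.

From now on, $p=2$ and $\lambda_2=-1$.

*Step 2: a graph.* Let $t\in G$ be an involution, and let $N\le\Pi$ be open and normal in $G$. Consider a cusp $I$ whose $N$-orbit is fixed by $t$. Its normalizer $D$ in $N\langle t\rangle$ is an extension of $\mathbb Z/2$ by $J=I\cap N\cong\widehat{\mathbb Z}$, with action given by $\lambda$.

In a Sylow 2-subgroup of $D$, the square of any element outside $J$ lies in $\mathbb Z_2$ and is fixed by $-1$. So $D$ contains an involution $u$. All its involutions then form the coset $uJ^-$, where
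$$J^-=\ker(1+\lambda)\cong\prod_{\ell:\ \lambda_\ell=-1}\mathbb Z_\ell .$$
Conjugation by $J$ changes them by $2J^-$. Hence there are exactly two $J$-classes of involutions in $D$, and their images in $H_1(N\langle t\rangle,\mathbb F_2)$ differ by $[I]_N$.

Define a finite graph $\mathcal G_{N,t}$ as follows. Its vertices are the $N$-classes of involutions in $Nt$. It has one edge for each $t$-fixed element of $N\backslash\mathcal C$, joining the two classes just described. The class of an involution is incident to an edge exactly when the involution normalizes a cusp in that $N$-orbit.

By Lemmas 1(e) and 2(b), this graph has at least as many vertices as edges.

*Step 3: the case $N=\Pi$.* There are $n$ edges, and hence at least $n$ vertices. By Lemma 1(d), the vertices are linearly independent in the $n$-dimensional space $H_1(G,\mathbb F_2)=H_1(\Pi,\mathbb F_2)\oplus\mathbb F_2$. So there are exactly $n$ vertices.

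By the same independence, a set of edges is a cycle modulo 2 if and only if the corresponding classes $[x_i]$ sum to zero. This happens only for the empty set and the set of all edges. The graph is therefore a circuit of length $n$. In particular, every involution of $G$ normalizes cusps of two different types.

*Step 4: general $N$.* By Step 3, every vertex of $\mathcal G_{N,t}$ is incident to at least two distinct edges. There are at least as many vertices as edges, so every vertex is incident to exactly two. Thus the cusps normalized by $t$ lie in exactly two $N$-orbits.

This holds for all $N$, so $t$ normalizes exactly two cusps $I,I'$, and their types differ. The group $C_\Pi(t)$ permutes these two cusps and preserves types. Hence $C_\Pi(t)\subseteq I\cap I'=1$. Finally, $x_I^{1+\lambda}$ commutes with $t$, so $\lambda=-1$. ∎

## 4. Parenthesized braids

We use the operadic description of $\widehat{GT}$; see [Dr, §4], [Fr, Chapters 6 and 11], [Ho] and [DLL].

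Let $\mathcal B$ be the groupoid whose objects are the fully parenthesized words in one letter $\bullet$. The morphisms between two words of length $n$ are the elements of the profinite braid group $\widehat B_n$. We compose from right to left and number strands at the source. Write $P(U)\cong\widehat P_n$ for the group of pure braids at the word $U$.

There are two further operations. The first is juxtaposition $\otimes$. The second is cabling: $h[U_1,\dots,U_n]$ replaces the $i$-th strand of $h$ by parallel strands parenthesized as $U_i$. Let
$$\beta:\bullet\bullet\to\bullet\bullet,\qquad\alpha:(\bullet\bullet)\bullet\to\bullet(\bullet\bullet)$$
be the positive half twist and the trivial braid. They generate $\mathcal B$ topologically under composition, inversion, $\otimes$ and cabling.

The monoid $\underline{\widehat{GT}}$ consists of the continuous functors $\mathcal B\to\mathcal B$ that fix the objects, preserve underlying permutations, and commute with $\otimes$ and cabling. These are the object-fixing endomorphisms of the operad $\widehat{\mathrm{PaB}}$, written without labels. The group $\widehat{GT}$ is its group of units. We use the following standard result from the references above.

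> **Presentation theorem.** The map $\varphi\mapsto(\varphi(\beta),\varphi(\alpha))$ is a bijection from $\underline{\widehat{GT}}$ to the set of pairs $(b,a)$ that have the same sources, targets and permutations as $(\beta,\alpha)$ and satisfy $\mathrm{Pent}(a)$, $\mathrm{Hex}(b,a)$ and $\mathrm{Hex}(b^{-1},a)$, where
> $$\mathrm{Pent}(a):\quad a[\bullet,\bullet,\bullet\bullet]\;a[\bullet\bullet,\bullet,\bullet]=(1\otimes a)\;a[\bullet,\bullet\bullet,\bullet]\;(a\otimes1),$$
> $$\mathrm{Hex}(b,a):\quad a\;b[\bullet,\bullet\bullet]\;a=(1\otimes b)\;a\;(b\otimes1).$$
> For such a pair, $b=\beta^\lambda$ and $a=\alpha f$, with $\lambda\in1+2\widehat{\mathbb Z}$ and $f\in[\widehat P_3,\widehat P_3]$.

Deleting any strand of $f$ gives the trivial braid. Checking on generators, it follows that every $\varphi$ commutes with deletion of strands. Complex conjugation is given by $c(\beta)=\beta^{-1}$ and $c(\alpha)=\alpha$.

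For a word $U$ of length $n\ge3$, let $K(U)\le P(U)$ be the kernel of deletion of the first strand. By the split Fadell–Neuwirth sequence, $K(U)$ is the profinite fundamental group of a sphere with $n$ punctures, namely the other $n-1$ points and $\infty$.

**Lemma 4.** An element $\varphi=(\lambda,f)\in\underline{\widehat{GT}}$ acts on $K(U)$ with multiplier $\lambda$.

*Proof.* Each puncture loop has the form $x=q^{-1}\omega q$, where $q$ is a morphism and $\omega$ is obtained from $\beta^{\pm2}$ by cabling and by tensoring with identities. For the puncture $\infty$, take $\omega=\beta^{-2}[\bullet,V]$ with $V$ of length $n-1$.

We have $\varphi(\omega)=\omega^\lambda$, and $\varphi(q)=qu$ for some $u\in P(U)$. Hence $\varphi(x)=u^{-1}x^\lambda u$. Discrete pure braids preserve the $K(U)$-conjugacy class of $x$. By compactness, so does $u$. ∎

From now on, $\Pi=K((\bullet\bullet)\bullet)$. It is free of rank two. The group $\widehat P_3$ is the direct product of $\Pi$ and its centre, so $[\widehat P_3,\widehat P_3]=[\Pi,\Pi]$.

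**Proof of Theorem B.** Let $\varphi=(\lambda,f)\in\underline{\widehat{GT}}$. Suppose that a prime $\ell$, necessarily odd, divides $\lambda$. The hyperbolic triangle group of type $(\ell,2,7)$ is residually finite. So $\Pi$ has a finite quotient in which $x_1,x_2,x_3$ have orders $\ell,2,7$. By Lemma 4, in this quotient $\varphi(x_1)$ is trivial, $\varphi(x_2)$ has order two, and $\varphi(x_3)$ has odd order. Their product is $1$, a contradiction. Hence $\lambda$ is a unit.

Each $\varphi(x_i)$ therefore generates a cusp $I_i$ of type $i$. If $N\supseteq\varphi(\Pi)$ is open, then $\sum_i[I_i]_N=0$ in $H_1(N,\mathbb F_2)$. Lemma 2(a) gives $\Pi=NI_1=N$. Thus $\varphi(\Pi)=\Pi$.

The image of $\varphi$ now contains $\beta$ and $\alpha=\varphi(\alpha)f^{-1}$, so it is all of $\mathcal B$. A surjective endomorphism of a finitely generated profinite group is bijective, so $\varphi$ is invertible. ∎

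**Proposition 5.** Let $\sigma\in\widehat{GT}$ have prime order. Then $\sigma^2=1$ and $\sigma(\beta)=\beta^{-1}$. For every word $U$, the only $\sigma$-fixed element of $P(U)$ is $1$.

*Proof.* The action of $\widehat{GT}$ on $\Pi$ is faithful. Indeed, $(\lambda,f)$ sends the cusp generator $z=\alpha^{-1}\beta^{-2}[\bullet,\bullet\bullet]\alpha$ to $f^{-1}z^\lambda f$. If this equals $z$, then $\lambda=1$ and $f\in\langle z\rangle\cap[\Pi,\Pi]=1$. So Theorem 3 applies to $\sigma$ acting on $\Pi$, and gives $\sigma^2=1$ and $\lambda=-1$.

The last assertion is now clear for words of length at most two. For a longer word $U$, a fixed element lies in $K(U)$ by induction. Since $\lambda=-1$, the action of $\sigma$ on $K(U)$ has order two. By Theorem 3, the fixed element is trivial. ∎

## 5. The associator and braiding of an involution

Fix an involution $\sigma=(-1,f)\in\widehat{GT}$, and put $G=\Pi\rtimes\langle\sigma\rangle$. As in [LS1], we use conjugacy of torsion elements to trivialize cocycles.

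**Lemma 6.** There is a pure braid $a:(\bullet\bullet)\bullet\to\bullet(\bullet\bullet)$ with $\sigma(a)=a$. It satisfies $\mathrm{Pent}(a)$.

*Proof.* From $\sigma^2(\alpha)=\alpha$ we get $f\,\sigma(f)=1$. So $f\sigma\in G$ is an involution. It has the same image as $\sigma$ in $G^{\mathrm{ab}}$, and by Lemma 1(d) the two are conjugate. Thus $f=u\,\sigma(u)^{-1}$ for some $u\in\Pi$. Then $a=\alpha u$ is fixed by $\sigma$.

The two sides of $\mathrm{Pent}(a)$ are $\sigma$-fixed pure braids with the same source and target. They agree by Proposition 5. ∎

A *marked word* $U$ is a word with one distinguished letter $*$. Let $U^+$ be obtained by replacing $*$ with a pair $(\bullet\bullet)$, and let $s_U\in\operatorname{Aut}(U^+)$ be the half twist $\beta$ on that pair.

A *pair braid* $h:U^+\to V^+$ is a morphism taking the first and second letters of the pair to the first and second letters of the pair, respectively. For $i=1,2$, let $p_i(h):U\to V$ be obtained by keeping the $i$-th strand of the pair and deleting the other one. Define
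$$\theta(h)=s_V^{-1}\,\sigma(h)\,s_U.$$
The operation $\theta$ respects composition. Since $\sigma(s_U)=s_U^{-1}$, and since $s_U$ exchanges the two strands of the pair,
$$\theta^2=1,\qquad p_1\theta=\sigma p_2,\qquad p_2\theta=\sigma p_1.\tag{4}$$

Call $h$ *real* if $\theta(h)=h$. When $\sigma=c$, this condition models motions in which the two points of the pair stay complex conjugate while the other points stay real.

Reality is preserved by tensoring with identities and by cabling strands outside the pair. If $q:U\to V$ takes $*$ to $*$, let $q^+$ be obtained by doubling that strand. Then $q^+s_U=s_Vq^+$, so $\theta(q^+)=\sigma(q)^+$. In particular, doubling any strand of $a$ gives a real pair braid.

**Lemma 7.** There is a real pair braid $w:(*\,\bullet)^+\to(\bullet\,*)^+$.

*Proof.* Work in $\widehat B_3\rtimes\langle\sigma\rangle$, where $\widehat B_3=\operatorname{Aut}((\bullet\bullet)\bullet)$. Put
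$$s=\beta\otimes1,\qquad s'=a^{-1}(1\otimes\beta)a.$$
Both are inverted by $\sigma$, so $\vartheta_1=s^{-1}\sigma$ and $\vartheta_2=s'^{-1}\sigma$ are involutions.

Let $F$ be the commutator subgroup of $\widehat B_3$, which is the kernel of the exponent sum. Then $\vartheta_2\in F\vartheta_1$. The group $B_3$ is the group of the trefoil knot, which is fibred of genus one with Alexander polynomial $X^2-X+1$. Hence $F$ is free profinite of rank two, and $s$ acts on $H^1(F,\mathbb F_2)$ with order three.

Since $\vartheta_1$ inverts $s$, it acts nontrivially on this two-dimensional space. The space is therefore a free $\mathbb F_2[\langle\vartheta_1\rangle]$-module. By Lemma 1(a), all involutions in $F\vartheta_1$ are $F$-conjugate.

Choose $v\in F$ with $v\vartheta_1v^{-1}=\vartheta_2$, that is, $\sigma(v)=s'vs^{-1}$. Then $w=av$ satisfies
$$\sigma(w)=(1\otimes\beta)\,w\,(\beta\otimes1)^{-1}.$$
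The permutation of $w$ is even, and this equation shows that it conjugates $(12)$ to $(23)$. So it is $1\mapsto2\mapsto3\mapsto1$. Thus $w$ is a pair braid, and the equation says that it is real. ∎

Define
$$b=p_1(w):\bullet\bullet\to\bullet\bullet.$$
Its permutation is the transposition.

## 6. The hexagon

**Proposition 8.** The equation $\mathrm{Hex}(b,a)$ holds.

Consider the marked words $U_1=(*\,\bullet)\bullet$, $U_2=(\bullet\,*)\bullet$ and $U_3=\bullet(\bullet\,*)$. Define real pair braids $h_i:U_1^+\to U_i^+$ and $h_3':U_1^+\to U_3^+$ by
$$h_1=1,\qquad h_2=w\otimes1,\qquad h_3=(1\otimes w)\;a[\bullet,\bullet\bullet,\bullet]\;(w\otimes1),$$
$$h_3'=a[\bullet,\bullet,\bullet\bullet]\;w[\bullet,\bullet,\bullet\bullet]\;a[\bullet\bullet,\bullet,\bullet].$$
The two sides of $\mathrm{Hex}(b,a)$ are $p_1(h_3')$ and $p_1(h_3)$. Put
$$h=h_3^{-1}h_3',\qquad g=p_1(h).$$
We must prove that $g=1$.

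Let $P\le P(U_1^+)$ consist of the pure braids that become trivial when both strands of the pair are deleted. The braid $h$ is pure and real. Deleting its pair gives a $\sigma$-fixed pure braid, so $h\in P$ by Proposition 5. In particular, $g\in\Pi$.

Put $q_i=p_1(h_i)$, and define involutions
$$t_i=q_i^{-1}\sigma(q_i)\cdot\sigma\in G\qquad(i=1,2,3).$$
The linking numbers of the first strand with the other two define a homomorphism $\Pi\to\mathbb F_2^2$. It extends to $G$ by $\sigma\mapsto0$. Because $\sigma$ inverts $\widehat B_2$, its value on $t_i$ records which unmarked strands exchange order with $*$ under $q_i$. The three values are $(0,0)$, $(1,0)$ and $(1,1)$, so the $t_i$ are pairwise nonconjugate.

By Theorem 3, the set $T$ of involutions of $G$ is therefore the disjoint union of three free $\Pi$-orbits, those of $t_1,t_2,t_3$.

For a profinite set $Y$, we view $\mathbb F_2[[Y]]$ as the space of finitely additive $\mathbb F_2$-valued measures on the clopen subsets of $Y$. We write $[y]$ for a point mass. The group $G$ acts on $T$ by conjugation.

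**Lemma 9.** There is a continuous map $\delta:G\to\mathbb F_2[[T]]$ such that
$$\delta(uv)=\delta(u)+u\cdot\delta(v),\qquad\delta(t_i)=[t_i]\quad(i=1,2,3),\qquad\delta(g)=0.$$

When $\sigma=c$, the cocycle $\delta$ records which lifts of the three real arcs of $\mathbb P^1\smallsetminus\{0,1,\infty\}$ a path crosses.

*Proof.* *Step 1: notation.* Put $s=s_{U_1}$, $d=s^2$ and $E=P\rtimes\langle\sigma\rangle$. In $\operatorname{Aut}(U_1^+)\rtimes\langle\sigma\rangle$, conjugation by the involution $\vartheta=s^{-1}\sigma$ preserves $E$. It agrees with $\theta$ on $P$ and sends $\sigma$ to $d^{-1}\sigma$. We denote this automorphism of $E$ by $\theta$ as well.

Extend $p_1,p_2$ to homomorphisms $E\to G$ by $\sigma\mapsto\sigma$. Doubling the marked strand gives a common section $\Delta:G\to E$, with $\Delta(\sigma)=\sigma$. Elements of $\Delta(G)$ conjugate $d$ to $d^{\pm1}$.

Put $\rho_1=p_1$ and $\rho_2=p_1\theta$. By (4), $\rho_2(e)=\sigma\,p_2(e)\,\sigma$ for all $e\in E$. Composition with $\theta$ exchanges $\rho_1$ and $\rho_2$.

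The group $K=\ker p_2=K(U_1^+)$ is free on the standard pure braid generators $x_{12}=d$, $x_{13}$ and $x_{14}$. The map $p_1$ kills $d$ and sends $x_{13},x_{14}$ to a basis of $\Pi$. Hence
$$R=\ker\rho_1\cap\ker\rho_2$$
is the normal closure of $d$ in $K$.

Let $Z=\{e\in E:\rho_1(e)=\rho_2(e)\}$. The map $\rho_1:Z\to G$ has kernel $R$. It is surjective: a preimage of $u\in G$ is $e'\Delta(\sigma u\sigma)$, where $e'\in K$ satisfies $p_1(e')=u(\sigma u\sigma)^{-1}$.

*Step 2: an abelian quotient of $R$.* This is a mod 2 form of the cuspidally abelian quotient used in [Mo]. Let $Y=\Pi\sigma\subset G$, and let $\iota:Y\to Y$ be inversion. The fixed set of $\iota$ is $T$.

We claim that there is a homomorphism $\eta:R\to\mathbb F_2[[Y]]$ with
$$\eta(ede^{-1})=[\,p_1(e)\,p_2(e)^{-1}\sigma\,]=[\,\rho_1(e)\,\sigma\,\rho_2(e)^{-1}]\qquad(e\in E).\tag{5}$$
Let $\Pi$ act on $Y$ by left translation. Map $K$ to $\mathbb F_2[[Y]]\rtimes\Pi$ by $d\mapsto([\sigma],1)$ and $x_{1j}\mapsto(0,p_1(x_{1j}))$ for $j=3,4$. The restriction $\eta$ of this map to $R$ satisfies (5) for $e\in K$.

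A general $e\in E$ has the form $e'\Delta(p_2(e))$, with $e'\in K$ and $p_1(e')=p_1(e)p_2(e)^{-1}$. Then $ede^{-1}=e'd^{\pm1}e'^{-1}$, which proves (5).

The conjugates of $d$ generate $R$, and $\theta(d)=d^{-1}$. So (5) implies
$$\eta(\theta(\xi))=\iota\,\eta(\xi),\qquad\eta(e\xi e^{-1})=\rho_1(e)\cdot\eta(\xi)\qquad(\xi\in R,\ e\in Z),\tag{6}$$
where $G$ now acts on $Y$ by conjugation.

*Step 3: restricting invariant measures to $T$.* Let $\mu\in\mathbb F_2[[Y]]$ be $\iota$-invariant. For a clopen set $S\subseteq T$, choose an $\iota$-invariant clopen set $\widetilde S\subseteq Y$ with $\widetilde S\cap T=S$. Define $\mu^\flat(S)=\mu(\widetilde S)$.

This does not depend on the choice. The symmetric difference of two choices is a clopen set on which $\iota$ acts freely. By compactness it has the form $A\sqcup\iota A$ with $A$ clopen, so its measure is $2\mu(A)=0$.

The map $\mu\mapsto\mu^\flat\in\mathbb F_2[[T]]$ is linear, continuous and $G$-equivariant. It kills every measure of the form $\nu+\iota\nu$, and it sends $[t]$ to $[t]$ for $t\in T$.

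*Step 4: the cocycle.* For $u\in G$, choose $e\in Z$ with $\rho_1(e)=u$. The element $e\,\theta(e)^{-1}$ lies in $R$ and is inverted by $\theta$. By (6), its image under $\eta$ is $\iota$-invariant. Define
$$\delta(u)=\eta\bigl(e\,\theta(e)^{-1}\bigr)^\flat.$$
Replacing $e$ by $\xi e$, with $\xi\in R$, adds $(\eta(\xi)+\iota\eta(\xi))^\flat=0$. So $\delta$ is well defined. It is continuous because $Z\to G$ is a quotient map. The cocycle identity follows from (6) and
$$ee'\,\theta(ee')^{-1}=e\bigl(e'\theta(e')^{-1}\bigr)e^{-1}\cdot e\,\theta(e)^{-1}.$$
Since $\theta(h)=h$, we have $h\in Z$ and $\delta(g)=0$.

*Step 5: the values at $t_i$.* Put $s_i=h_i^{-1}s_{U_i}h_i$, and consider the involution $\tau_i=h_i^{-1}\sigma(h_i)\cdot\sigma$. Since $h_i$ is real,
$$\tau_i=s_is^{-1}\sigma=s_i\vartheta.$$
In particular $\tau_i\in E$, and $\rho_1(\tau_i)=t_i$. Put $e_i=h_i^{-1}q_i^+\in P$. Then
$$\tau_i\,\theta(\tau_i)^{-1}=(\tau_i\vartheta)^2=s_i^2=e_i\,d\,e_i^{-1}.$$
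This element lies in $R$, so $\tau_i\in Z$.

We have $p_1(e_i)=1$. By (4), $p_2(h_i)=\sigma(q_i)$, so $p_2(e_i)=\sigma(q_i)^{-1}q_i$. Formula (5) gives $\eta(e_ide_i^{-1})=[t_i]$. Hence $\delta(t_i)=[t_i]$. ∎

**Proof of Proposition 8.** Let $N\le\Pi$ be open and normal in $G$, and put $m=[\Pi:N]$. Let $A$ be the space of functions $\psi:T\to\mathbb F_2$ that are constant on $N$-orbits. Since $T$ consists of three free $\Pi$-orbits, these functions are continuous and $\dim A=3m$.

For $\psi\in A$, define $\Phi_\psi:G\to\mathbb F_2$ by integrating $\psi$ against $\delta$:
$$\Phi_\psi(u)=\langle\psi,\delta(u)\rangle.$$
By Lemma 9, for $\nu\in N$ and $u\in G$,
$$\Phi_\psi(\nu u)=\Phi_\psi(\nu)+\Phi_\psi(u),\tag{7}$$
$$\Phi_\psi(ut_i)=\Phi_\psi(u)+\psi(ut_iu^{-1}).\tag{8}$$

By (7), $\psi\mapsto\Phi_\psi|_N$ is a linear map $A\to\operatorname{Hom}(N,\mathbb F_2)$. The group $N$ is free of rank $m+1$. So the kernel $A_0$ of this map satisfies
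$$\dim A_0\ge3m-(m+1)=2m-1.$$

For $\psi\in A_0$, equation (7) shows that $\Phi_\psi$ factors through $G/N$ and vanishes at the identity. Such functions form a space of dimension $|G/N|-1=2m-1$. By (8), $\Phi_\psi$ determines $\psi$. Comparing dimensions, *every* function on $G/N$ that vanishes at the identity is of the form $\Phi_\psi$.

Since $\delta(g)=0$, all these functions vanish at $g$. Therefore $g\in N$. As $N$ was arbitrary, $g=1$. ∎

## 7. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Let $H\le\widehat{GT}$ be finite and nontrivial. The character $\lambda_2$ maps $H$ into the torsion subgroup $\{\pm1\}$ of $\mathbb Z_2^\times$. By Proposition 5, its kernel contains no element of prime order. Hence $H=\langle\sigma\rangle$ for an involution $\sigma$.

Take $a$ and $b$ as in §5. We have $\sigma(a)=a$. We also have $\sigma(b)=b^{-1}$, because $\sigma$ inverts $\widehat B_2$. Lemma 6 gives $\mathrm{Pent}(a)$, and Proposition 8 gives $\mathrm{Hex}(b,a)$. Applying $\sigma$ to the latter gives $\mathrm{Hex}(b^{-1},a)$.

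By the presentation theorem, there is $\varphi\in\underline{\widehat{GT}}$ with $\varphi(\alpha)=a$ and $\varphi(\beta)=b$. By Theorem B, $\varphi\in\widehat{GT}$. Finally,
$$\sigma\varphi(\alpha)=a=\varphi c(\alpha),\qquad\sigma\varphi(\beta)=b^{-1}=\varphi c(\beta).$$
Thus $\sigma=\varphi c\varphi^{-1}$. ∎

**Proof of Corollary C.** By [HMM, Corollary C] and [HS],
$$\operatorname{Out}(\widehat\Gamma_n)=\Sigma_n\times\widehat{GT}\qquad(n\ge5),$$
where $\Sigma_n$ acts by permuting the punctures.

Let $c'$ be the image of the generator of the factor $\mathbb Z/2$ of $\Gamma_n^\pm/\Gamma_n$. It acts by $-1$ on the abelianization, so it is nontrivial. It centralizes $\Sigma_n$, so it is an involution in the factor $\widehat{GT}$. By Theorem A, every finite subgroup of $\Sigma_n\times\widehat{GT}$ is conjugate into $\Sigma_n\times\langle c'\rangle$.

Suppose that $(\pi,\gamma)$ conjugates one subgroup $H$ of $\Sigma_n\times\langle c'\rangle$ to another. Either $H\subseteq\Sigma_n$, or $\gamma$ centralizes $c'$. In both cases $\gamma$ centralizes $H$, so the two subgroups are already conjugate by $\pi$. This proves the first assertion.

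The group $\widehat\Gamma_n$ has trivial centre, being an iterated extension of nonabelian free profinite groups. An extension of a finite group $Q$ by $\widehat\Gamma_n$ is therefore determined, up to isomorphism, by the conjugacy class of its outer action $Q\to\operatorname{Out}(\widehat\Gamma_n)$. By the first assertion, we may assume that this action factors through $\Gamma_n^\pm/\Gamma_n$. The extension is then the profinite completion of the pullback of $\Gamma_n^\pm$ along $Q\to\Gamma_n^\pm/\Gamma_n$. ∎
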